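\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\esc}{\operatorname{esc}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\e}{\varepsilon}

\title{An Explicit, Diameter-Free Margulis Lemma\\ for Gromov-Hyperbolic Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Besson, Courtois, Gallot and Sambusetti proved a Margulis Lemma for co-compact actions on $\delta$-hyperbolic spaces of entropy at most $H$. Their constant depends on $\delta$, on $H$ and on the diameter of the quotient, and it is not explicit. We prove the lemma for all proper actions, co-compact or not, with an explicit constant depending only on $\delta$ and $H$. The proof has two ingredients. One is a Bishop-Gromov inequality for orbits which needs no co-compactness. The other is an effective form of the theorem of Breuillard, Green and Tao: a $K$-approximate group is covered by $\exp((2K)^{O(1)})$ cosets of a finite-by-nilpotent subgroup.
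\end{abstract}

\tableofcontents

\section{Introduction}

A discrete group of isometries whose generators barely move some point ought to be algebraically small. For Riemannian manifolds this principle is the Margulis Lemma (see \cite{BGS}).

\begin{theorem}[Margulis]
For each $n$ there is $\e(n)>0$ with the following property. If a discrete group of isometries of an $n$-dimensional Hadamard manifold with sectional curvature in $[-1,0]$ is generated by elements which move a given point by at most $\e(n)$, then it is virtually nilpotent.
\end{theorem}

V.~Kapovitch and B.~Wilking \cite{KW} weakened the curvature hypothesis to a lower bound on the Ricci curvature. E.~Breuillard, B.~Green and T.~Tao \cite[Corollary 11.17]{BGT} weakened it to a packing condition, by means of their structure theorem for approximate groups. For Gromov-hyperbolic spaces, G.~Besson, G.~Courtois, S.~Gallot and A.~Sambusetti \cite{BCGS} replaced these local conditions by a bound on an asymptotic invariant.

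Let a group $\Gamma$ act by isometries on a metric space $(X,d)$. We write $\Sigma_R(x)=\{\gamma\in\Gamma : d(x,\gamma x)\le R\}$, and $\Gamma_R(x)$ for the subgroup generated by this set. The action is \emph{proper} if all the sets $\Sigma_R(x)$ are finite.

\begin{defi}
The entropy of a proper action is
$$\Ent_\Gamma(X)=\liminf_{R\to+\infty}\frac1R\ln\#\Sigma_R(x).$$
\end{defi}

The choice of $x$ is irrelevant. For a co-compact action this is the number $\Ent(X,d)$ of \cite{BCGS}. For any finitely generated $\Gamma$ it is at most the entropy of $(X,d,\mu)$, whatever the non-zero invariant measure $\mu$ (\cite[Proposition 3.3 and Lemma 3.6]{BCGS}). The curvature-free Margulis Lemma reads as follows.

\begin{theorem}[{\cite[Theorem 5.21]{BCGS}}]\label{old}
Let $\Gamma$ act properly by isometries on a proper $\delta$-hyperbolic space $X$, with $\Ent_\Gamma(X)\le H$ and $\diam(\Gamma\backslash X)\le D$. Then $\Gamma_r(x)$ is virtually cyclic for all $x\in X$ and all
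$$r\le \frac{20(D+\delta)}{N\big(\lfloor 3^{12}e^{490H(D+\delta)}\rfloor+1\big)}.$$
\end{theorem}

Here $N(\cdot)$ is the non-explicit function of \cite[Corollary 11.2]{BGT}. Thus Theorem \ref{old} falls short of the classical lemma in two respects: it needs a bound on the diameter, and it gives no numerical value for the constant.

The later results known to us also need either a diameter bound or a packing condition. The systolic estimate of \cite{BCGS2} depends on $D$, and its version for quasiconvex-cocompact groups in \cite{Ca} depends on the co-diameter of the quasiconvex hull. The uniform growth and Tits alternative theorems of E.~Breuillard and K.~Fujiwara \cite[Theorem 1.13]{BF} and of N.~Cavallucci and A.~Sambusetti \cite{CS} allow non-compact quotients, but assume a packing condition on $X$. The constants of all these results go back to \cite{BGT}.

Our main result removes both limitations. Throughout the paper we put
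\begin{equation}\label{nu}
\nu(s)=\big\lfloor \exp\big(\exp(10^6(1+s))\big)\big\rfloor .
\end{equation}
No attempt has been made to optimize the numerical values. We prove (see Theorem \ref{main}):

\begin{theorem}\label{intro:main}
Let $\delta,H>0$, and let $\Gamma$ be any group acting properly by isometries on a geodesic $\delta$-hyperbolic space $X$, with $\Ent_\Gamma(X)\le H$. For every $x\in X$ and every
$$r\le\e_0(\delta,H):=\frac{1}{H\,\nu(1+19\delta H)},$$
the group $\Gamma_r(x)$ is virtually nilpotent. More precisely, it has a finite-by-nilpotent subgroup of index at most $\nu(1+19\delta H)$. If $X$ is proper and $\Gamma\backslash X$ is compact, of arbitrary diameter, then $\Gamma_r(x)$ is virtually cyclic.
\end{theorem}

The group may contain torsion and parabolic elements. There is also a version at every scale: for all $R\ge0$, the set $\Sigma_R(x)$ is covered by $\nu(H(R+19\delta))$ cosets of a finite-by-nilpotent subgroup.

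The geometric half of the proof is the following statement (see Theorem \ref{doubling}). It takes over the role of the Bishop-Gromov inequality of \cite[Theorem 5.1]{BCGS}.

\begin{theorem}\label{intro:doubling}
Under the hypotheses of Theorem \ref{intro:main}, every set $\Sigma_R(x)$ lies in a finite symmetric set $A\subset\Gamma$ such that $\#A^{500}\le 4002\,e^{4003H(R+19\delta)}\,\#A$.
\end{theorem}

We do not prove doubling at the given point $x$. Instead we move to a point where a suitable power of $\Sigma_R(x)$ has almost minimal displacement. Around such a point, a failure of doubling can be reproduced indefinitely along the orbit, and this creates entropy.

The algebraic half concerns arbitrary groups (see Theorem \ref{effective}).

\begin{theorem}\label{intro:effective}
Let $A$ be a finite symmetric subset of a group, containing the identity, such that $\#A^{500}\le K\,\#A$. Then $A$ is covered by at most $\exp\big((1000K)^{240}\big)$ left cosets of a finite-by-nilpotent subgroup.
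\end{theorem}

A $K$-approximate group satisfies the hypothesis with $K^{499}$ in place of $K$. With an unspecified number of cosets, the statement follows from \cite[Theorem 1.6]{BGT}. That theorem also bounds the rank and the step of the nilpotent quotient, which we do not do. Its proof builds on the work of E.~Hrushovski \cite{Hr} and passes through ultraproducts and the solution of Hilbert's fifth problem. We know of no earlier explicit bound; the question is raised in \cite{JKR} even for groups of bounded exponent. The effective theorem of Y.~Shalom and T.~Tao \cite{ST} requires a bound on the cardinality of a ball, rather than on a ratio of cardinalities, so it does not apply here. Our proof is finitary and self-contained. The ideas that it borrows are listed at the start of Section \ref{sec:effective}.

Among the consequences, let us single out the following one (see Theorem \ref{growth}).

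\begin{corollary}
Under the hypotheses of Theorem \ref{intro:main}, suppose that $X$ is proper. Let $S\subset\Gamma$ be a finite symmetric set, containing the identity, which generates a non virtually nilpotent group. Then $S^{44\,\nu(35\delta H)}$ contains two elements which generate a free semi-group.
\end{corollary}

The paper is organized as follows. Section \ref{sec:notations} fixes the conventions. Sections \ref{sec:doubling} and \ref{sec:effective}, which are independent of each other, prove Theorems \ref{intro:doubling} and \ref{intro:effective}. Section \ref{sec:margulis} combines them. Section \ref{sec:applications} gives applications to growth, to actions on general metric spaces, to the systole, and to manifolds with Ricci curvature bounded from below. The elementary facts on hyperbolic spaces that we need are proved in the Appendix.

\section{Definitions and notations}\label{sec:notations}

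The identity of a group is written $1$. From now on a subset $S$ of a group is called \emph{symmetric} if $S=S^{-1}$ \emph{and} $1\in S$. The set of products of $n$ elements of $S$ is $S^n$, with $S^0=\{1\}$. We write $g^c=c^{-1}gc$ and $[g,h]=g^{-1}h^{-1}gh$.

A group $G_0$ is \emph{finite-by-nilpotent} if it has a finite normal subgroup $F$ such that $G_0/F$ is nilpotent. This property passes to subgroups. It implies that $G_0$ is virtually nilpotent, because the centralizer of $F$ has finite index and is a central extension of a nilpotent group.

The Gromov product is $(u|v)_w=\frac12\big(d(w,u)+d(w,v)-d(u,v)\big)$. We use the same notion of thin triangles as \cite{BCGS}, but we assume that $X$ is proper only when we say so.

\begin{defi}\label{hyp}
A geodesic space is \emph{$\delta$-hyperbolic} if, for all geodesic segments $[w,u]$ and $[w,v]$ and all $s\in[0,(u|v)_w]$, the points of these two segments at distance $s$ from $w$ are at most $\delta$ apart.
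\end{defi}

We always take $\delta>0$ and $H>0$, which loses nothing since both are upper bounds.

\begin{defi}
Let $\Gamma$ act by isometries on $X$ and let $S\subset\Gamma$ be finite. We put
$$L(S,x)=\max_{\sigma\in S}d(x,\sigma x),\qquad L(S)=\inf_{x\in X}L(S,x).$$
The asymptotic displacement of $\gamma\in\Gamma$ is $\ell(\gamma)=\lim_{k\to+\infty} d(x,\gamma^kx)/k$.
\end{defi}

The number $L(S)$ is the joint minimal displacement of \cite{BF}; it is called $L^*(S)$ in \cite{BCGS}. Since $R\mapsto\#\Sigma_R(x)$ is non-decreasing, we have, for all $a,m>0$ and $b\ge0$,
\begin{equation}\label{entlower}
\Big(\forall k\in\mathbb N,\quad \#\Sigma_{ak+b}(x)\ge m^k\Big)\ \Longrightarrow\ \ln m\le a\,\Ent_\Gamma(X).
\end{equation}

\section{Entropy and doubling without co-compactness}\label{sec:doubling}

\emph{Throughout this section, $\Gamma$ acts properly by isometries on a $\delta$-hyperbolic space $X$, and $\Ent_\Gamma(X)\le H$.}

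\subsection{A Bishop-Gromov inequality along an orbit}

In the next inequality, the displacement of a finite set plays the part that the diameter of the quotient plays in \cite[Theorem 5.1]{BCGS}.

\begin{prop}\label{BG}
Let $T\subset\Gamma$ be a finite symmetric set with $L(T)>9\delta$. Let $y\in X$ be such that $D:=L(T,y)\le L(T)+\delta$. Then, for every $R\ge0$,
$$\frac{\#\Sigma_R(y)}{\#\Sigma_{4D}(y)}\le\Big(\frac{2R}{D}+2\Big)\,e^{H(2R+3D)}.$$
\end{prop}

We write $|u|=d(y,u)$. We begin by showing that any point of the orbit can be pushed outwards, almost radially, without leaving the orbit.

\begin{lemma}\label{push}
For every $u\in\Gamma y$ and every $\rho'\ge|u|$, there is $u'\in\Gamma y$ such that
$$\rho'\le|u'|<\rho'+D\qquad\text{and}\qquad (u|u')_y\ge|u|-\tfrac D2-\delta .$$
\end{lemma}

\begin{proof}
Put $u_0=u$. Given $u_i=\gamma y$, apply Lemma \ref{extension} to $z=\gamma^{-1}y$. It provides $\sigma\in T$ such that $u_{i+1}:=\gamma\sigma y$ satisfies $|u_{i+1}|>|u_i|+\delta$ and $d(u_i,u_{i+1})\le D$. Let $k$ be the first index with $|u_k|\ge\rho'$, and put $u'=u_k$. Then $|u'|<\rho'+D$.

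We prove $(u_i|u_k)_y\ge|u_i|-\frac D2-\delta$ by downward induction on $i$. The case $i=k$ is clear. We have $(u_i|u_{i+1})_y\ge|u_i|-\frac D2$. The induction hypothesis gives $(u_{i+1}|u_k)_y\ge|u_{i+1}|-\frac D2-\delta\ge|u_i|-\frac D2$. Lemma \ref{chain} completes the step.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{BG}]
Call a set \emph{separated} if its points are at mutual distances $>4D$. Let $Z_0$ be a maximal separated subset of $\{u\in\Gamma y:|u|\le R\}$, and let $p=\#Z_0$. By maximality, $\Sigma_R(y)$ is covered by $p$ left translates of $\Sigma_{4D}(y)$. So it is enough to bound $p$.

A \emph{layer of height $\rho$} is a non-empty separated subset of $\{u\in\Gamma y:\rho\le|u|<\rho+D\}$. Let $Z$ be such a layer. Put $\rho'=\rho+R+2D$, and associate to each $u\in Z$ a point $u'$ as in Lemma \ref{push}. For distinct $u,v\in Z$ we have $(u|v)_y<\rho-D$. Lemma \ref{chain} therefore gives
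$$\min\big\{(u|u')_y,\ (u'|v')_y,\ (v'|v)_y\big\}<\rho-D+2\delta<\rho-\tfrac D2-\delta,$$
where we used $D>9\delta$. The first and third products are at least $\rho-\frac D2-\delta$. Hence $(u'|v')_y<\rho$, and so
$$d(u',v')>2(\rho'-\rho)=2R+4D.$$

For each $u\in Z$ choose $\gamma_u\in\Gamma$ with $\gamma_uy=u'$. By the last inequality, $\bigcup_{u\in Z}\gamma_uZ_0$ is a separated set of $p\,\#Z$ points of the orbit. Their distances to $y$ lie in $[\rho+2D,\rho+2R+3D)$. Cut this interval into at most $q:=\frac{2R}D+2$ half-open intervals of length at most $D$. One of them yields a layer of height at most $\rho+2R+3D$ with at least $(p/q)\,\#Z$ points.

Start from the layer $\{y\}$, of height $0$, and iterate. We obtain $\#\Sigma_{k(2R+3D)+D}(y)\ge(p/q)^k$ for every $k$. By \eqref{entlower}, $p\le q\,e^{H(2R+3D)}$.
\end{proof}

\subsection{Enlarging a finite set to a doubling set}

\begin{theorem}\label{doubling}
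Let $S\subset\Gamma$ be a finite symmetric set with $L(S)\le R$, and put $K=4002\,e^{4003H(R+19\delta)}$. There is a finite symmetric set $A$ with $S\subset A\subset\Gamma$ and $\#A^{500}\le K\,\#A$.
\end{theorem}

\begin{proof}
As in \cite{BF} and \cite[Proposition 5.18]{BCGS}, we ask whether $L(S^n)$ ever exceeds a fixed multiple of $\delta$.

\smallskip
\textbf{Case 1: $L(S^n)>9\delta$ for some $n$.} Take the least such $n$ and put $T=S^n$. If $n=1$, then $L(T)\le R$. If $n\ge2$, then $T\subset S^{2(n-1)}$, so $L(T)\le2L(S^{n-1})\le18\delta$. Choose $y$ and $D$ as in Proposition \ref{BG}; in both situations $D\le R+19\delta$. The set $A=\Sigma_{4D}(y)$ contains $S$, and $A^{500}\subset\Sigma_{2000D}(y)$. Proposition \ref{BG} gives $\#A^{500}\le4002\,e^{4003HD}\,\#A$.

\smallskip
\textbf{Case 2: $L(S^n)\le9\delta$ for all $n$.} We claim that $A=S^{512^j}$ works for some $j\ge0$. Otherwise $\#S^{512^{j+1}}>K\,\#S^{512^j}$ for all $j$, so that $\#S^{512^j}\ge K^j$. Fix $x\in X$. By Lemma \ref{log}, $S^{512^j}\subset\Sigma_{L(S,x)+30\delta+18\delta j}(x)$. Then \eqref{entlower} gives $K\le e^{18\delta H}$, which is false.
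\end{proof}

\section{Doubling and nilpotency, with explicit constants}\label{sec:effective}

\emph{In this section $G$ is an arbitrary group, and no metric space is involved.}

\begin{theorem}\label{effective}
Let $A\subset G$ be a finite symmetric set with $\#A^{500}\le K\,\#A$. There are a subgroup $G_0$ of $G$ and a normal subgroup $F$ of $G_0$ such that
\begin{itemize}
\item[(i)] $F\subset A^6$ and $G_0/F$ is nilpotent,
\item[(ii)] $A$ is covered by at most $\exp\big((1000K)^{240}\big)$ left cosets of $G_0$.
\end{itemize}
\end{theorem}

The strategy comes from the work of A.~Gleason \cite{Gl} and H.~Yamabe \cite{Ya} on Hilbert's fifth problem, as presented in \cite{Ta} and adapted to approximate groups in \cite[Section 8]{BGT}. From these sources we take the escape norm, the estimate of second differences of a convolution, and the use of a finite-dimensional eigenspace, as in the Peter-Weyl theorem, to exclude small subgroups. Property (b) below is a statement of the kind proved by T.~Sanders \cite{Sa} and by E.~Croot and O.~Sisask \cite{CrS}.

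The new point is that the Peter-Weyl step can be done in $G$ itself, with no passage to a limit. We truncate a convolution operator by a cut-off function and take a spectral projection. The losses are fixed powers of a large parameter $t$. On the other hand, if the cut-off function is a convolution of many factors, the error that it creates is as high a power of $1/t$ as we wish. We are left with sets whose density is only exponentially small in a power of $t$. These are handled by bump functions whose Lipschitz constant is logarithmic in the density.

\begin{defi}
A \emph{pseudo-norm} on $G$ is a function $N:G\to[0,+\infty)$ such that $N(1)=0$, $N(g^{-1})=N(g)$ and $N(gh)\le N(g)+N(h)$. Given a pseudo-norm $\|\cdot\|$, we put $V_\rho=\{g:\|g\|\le\rho\}$. The \emph{escape norm} of $g$ is $\esc(g)=1/n$, where $n$ is the least positive integer with $g^n\notin V_1$. If there is no such integer, $\esc(g)=0$.
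\end{defi}

The function $\esc$ need not be subadditive. Directly from the definition,
\begin{equation}\label{escbasic}
\esc(g^{-1})=\esc(g)\le\min(1,\|g\|),\qquad \esc(g^i)\le i\,\esc(g)\quad(i\in\mathbb N).
\end{equation}

Theorem \ref{effective} will follow from the next two propositions.

\begin{prop}\label{construct}
Let $A$ and $K$ be as in Theorem \ref{effective}, and put $t=1000K$. There is a pseudo-norm $\|\cdot\|$ on $G$ such that
\begin{itemize}
\item[(a)] $V_1\subset A^6$,
\item[(b)] for $0<\rho\le1$, the set $A$ is covered by at most $\exp\big(t^7/(1900\rho^3)\big)$ left translates of $V_\rho$,
\item[(c)] $\|g^c\|\le t^4\esc(g)+t^{-20}$ for all $g\in G$ and $c\in V_1$.
\end{itemize}
\end{prop}

\begin{prop}\label{gleason}
Let $t\ge1000$. Let $\|\cdot\|$ be a pseudo-norm on $G$ which satisfies (c), and such that $V_1$ is finite and $\#V_1\le\exp(t^7)\,\#V_{1/10}$. Let $G_0$ be the group generated by $\{g:\esc(g)\le t^{-77}\}$. Then $F=\{g:\esc(g)=0\}$ is a normal subgroup of $G_0$, contained in $V_1$, and $G_0/F$ is nilpotent.
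\end{prop}

We use the following notation for real functions on $G$. Put $\tau_gf(x)=f(g^{-1}x)$ and $\partial_g=\tau_g-I$. The convolution of finitely supported functions is $f*f'=\sum_yf(y)\,\tau_yf'$. We write $\|\cdot\|_p$ for the norm of $\ell^p(G)$, and $\|\cdot\|_\op$ for the operator norm on $\ell^2(G)$. Since $\partial_{gh}=\tau_g\partial_h+\partial_g$ and $\partial_{g^{-1}}=-\tau_{g^{-1}}\partial_g$, the maps $g\mapsto\|\partial_gf\|_p$ and $g\mapsto\|\partial_gB\|_\op$ are pseudo-norms, for every $f\in\ell^p(G)$ and every bounded operator $B$.

From $\partial_g\tau_y=\tau_y\partial_{g^y}$ we get
\begin{equation}\label{leibniz}
\partial_{h_j}\cdots\partial_{h_1}(f*f')=\sum_y(\partial_{h_1}f)(y)\ \tau_y\,\partial_{h_j^y}\cdots\partial_{h_2^y}f'.
\end{equation}
Every $y$ which contributes to this sum has the form $y'$ or $h_1y'$, with $y'\in\supp f$. \emph{If the $h_i$ commute with each other, then $h_i^y=h_i^{y'}$.} In that case only conjugates by elements of $\supp f$ occur.

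Finally, for $h\in G$ and $n\ge1$, the average $P_{h,n}=\frac1n\sum_{i=0}^{n-1}\tau_{h^i}$ commutes with $\partial_h$ and satisfies
\begin{equation}\label{average}
P_{h,n}\,\partial_h=\frac1n\,\partial_{h^n},\qquad I-P_{h,n}=-\frac1n\sum_{i=0}^{n-1}\partial_{h^i}.
\end{equation}

\subsection{An almost invariant spectral projection}

This subsection proves Proposition \ref{construct}. Note that $K\ge1$, so $t\ge1000$. Put
$$\mu=\frac{\mathbf 1_A}{\#A},\qquad \varphi=\mu*\mu*\mu,\qquad \psi_k=\varphi^{*k}*\mathbf 1_{A^{305}},\qquad\psi=\psi_{50}.$$
All the $\psi_k$ take values in $[0,1]$. The function $\psi$ equals $1$ on $A^{155}$ and vanishes outside $A^{455}$.

The operator $Mf=f*\mu$ is a self-adjoint contraction of $\ell^2(G)$ which commutes with every $\tau_g$. For a finitely supported function $w$, seen as a multiplication operator, let $Q_w=MwM$. Then $\|Q_w\|_\op\le\|w\|_\infty$ and $\tau_gQ_w\tau_g^{-1}=Q_{\tau_gw}$. If $0\le w\le\mathbf 1_{A^{500}}$, the operator $Q_w$ is non-negative, of finite rank, and
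\begin{equation}\label{trace}
\operatorname{tr}Q_w=\sum_xw(x)\,\|\tau_x\mu\|_2^2\le\frac{\#A^{500}}{\#A}\le K.
\end{equation}

Put $Q=Q_\psi$. By \eqref{trace}, at most $2Kt$ eigenvalues of $Q$, counted with multiplicity, exceed $\frac1{2t}$. Cut $(\frac1{2t},\frac1t)$ into $\lfloor2Kt\rfloor+1\le3Kt$ open intervals of equal length. One of them, say $(\lambda_-,\lambda_+)$, contains no eigenvalue, and
\begin{equation}\label{gap}
\lambda_+-\lambda_-\ge\frac1{6Kt^2}\ge\frac{100}{t^3}.
\end{equation}
Let $\Pi$ be the orthogonal projection onto the sum of the eigenspaces of $Q$ with eigenvalue at least $\lambda_+$. Then
\begin{equation}\label{Pi}
\operatorname{rank}\Pi\le2Kt,\qquad\Pi\le2t\,Q,\qquad\|(I-\Pi)Q\|_\op\le\lambda_-\le\frac1t.
\end{equation}
The pseudo-norm of Proposition \ref{construct} is
$$\|g\|=t\,\|\partial_g\Pi\|_\op .$$

\begin{lemma}\label{phi}
If $g\in V_1$ and $y\in A^{153}$, then $\|\partial_{g^y}\varphi\|_1\le t^{-1/2}$. Moreover, (a) holds.
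\end{lemma}

\begin{proof}
By \eqref{Pi}, $\|\partial_gQ\|_\op\le\|\partial_g\Pi\|_\op+2\|(I-\Pi)Q\|_\op\le3/t$. The function $M\tau_y\mu$ is supported in $A^{155}$, where $\psi=1$. Hence $Q\tau_y\mu=\tau_y\varphi$, and
$$\|\partial_{g^y}\varphi\|_2=\|\partial_g\tau_y\varphi\|_2\le\frac3t\,(\#A)^{-1/2}.$$
The support of $\partial_{g^y}\varphi$ has at most $2K\,\#A$ points. By the Cauchy-Schwarz inequality, $\|\partial_{g^y}\varphi\|_1\le\sqrt{18K}/t\le t^{-1/2}$.

For $y=1$ we get $\|\partial_g\varphi\|_1<2$. The supports $A^3$ and $gA^3$ of the probability measures $\varphi$ and $\tau_g\varphi$ must therefore meet, so $g\in A^6$.
\end{proof}

\begin{lemma}
Property (b) holds.
\end{lemma}

\begin{proof}
Let $Q'=Q_w$ with $w=\mathbf 1_{A^{456}}$. Let $\Pi'$ be the spectral projection of $Q'$ for the eigenvalues greater than $\rho^2/(32t^3)$. By \eqref{trace}, its rank is at most $32Kt^3/\rho^2$. For $a\in A$ we have $\tau_a\psi\le w$, so $\tau_a\Pi\tau_a^{-1}\le2t\,Q_{\tau_a\psi}\le2t\,Q'$. It follows that
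\begin{equation}\label{tail}
\|(I-\Pi')\tau_a\Pi\|_\op^2=\|(I-\Pi')\tau_a\Pi\tau_a^{-1}(I-\Pi')\|_\op\le2t\cdot\frac{\rho^2}{32t^3}=\Big(\frac{\rho}{4t}\Big)^2.
\end{equation}
The operators $\Pi'\tau_a\Pi$ lie in the unit ball of the space of linear maps from the range of $\Pi$ to the range of $\Pi'$. This normed space has dimension $m\le64K^2t^4/\rho^2$. By the usual volume comparison, its unit ball is covered by at most
$$\Big(1+\frac{8t}\rho\Big)^m\le\exp\Big(\frac{512K^2t^5}{\rho^3}\Big)\le\exp\Big(\frac{t^7}{1900\rho^3}\Big)$$
balls of radius $\rho/(4t)$. If $\Pi'\tau_a\Pi$ and $\Pi'\tau_{a'}\Pi$ lie in the same ball, then \eqref{tail} gives $\|(\tau_{a'}-\tau_a)\Pi\|_\op\le\rho/t$. This means that $a'\in aV_\rho$.
\end{proof}

The fifty factors in the definition of $\psi$ are used in the following lemma.

\begin{lemma}\label{smooth}
Let $g\in G$ and $n\ge1$ be such that $g^i\in V_1$ for $0\le i<n$. Let $c\in V_1$ and $h=g^c$. Then
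$$\|\partial_h\psi\|_\infty\le\frac4n+2t^{-25}.$$
\end{lemma}

\begin{proof}
We first prove the following claim. \emph{Let $0\le j\le k$, and let $h_1,\dots,h_j$ be commuting elements such that $\|\partial_{h_i^y}\varphi\|_1\le t^{-1/2}$ for all $i$ and all $y\in A^{3(j-1)}$. Then $\|\partial_{h_j}\cdots\partial_{h_1}\psi_k\|_\infty\le t^{-j/2}$.}

For $j=0$ this says that $\|\psi_k\|_\infty\le1$. For $j\ge1$, apply \eqref{leibniz} to $\psi_k=\varphi*\psi_{k-1}$. It gives
$$\|\partial_{h_j}\cdots\partial_{h_1}\psi_k\|_\infty\le\|\partial_{h_1}\varphi\|_1\ \max_{y\in A^3}\|\partial_{h_j^y}\cdots\partial_{h_2^y}\psi_{k-1}\|_\infty .$$
For $y\in A^3$, the elements $h_2^y,\dots,h_j^y$ satisfy the hypothesis of the claim at rank $j-1$. The claim follows by induction.

By (a), $cy\in A^{153}$ for every $y\in A^{147}$. Lemma \ref{phi} thus shows that the claim applies to any $j\le50$ elements taken, with repetitions, among $1,h,\dots,h^{n-1}$. Put $P=P_{h,n}$. By \eqref{average},
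$$\|(I-P)^j\psi\|_\infty\le t^{-j/2}\qquad(0\le j\le50).$$
Now $I=(I-P)^{50}+P\sum_{j=0}^{49}(I-P)^j$, so
$$\partial_h\psi=\partial_h(I-P)^{50}\psi+\frac1n\,\partial_{h^n}\sum_{j=0}^{49}(I-P)^j\psi .$$
The first term is bounded by $2t^{-25}$, and the second by $\frac2n\sum_jt^{-j/2}\le\frac4n$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{construct}]
It remains to prove (c). Let $g$, $n$, $c$ and $h$ be as in Lemma \ref{smooth}, and put $Z=(I-\Pi)\tau_h\Pi$.

We bound $Z$ by the standard perturbation argument for a spectral gap (see \cite{DK}). We have $\tau_hQ-Q\tau_h=Q_{\partial_h\psi}\,\tau_h$, and $Q$ commutes with $\Pi$. Therefore
$$\|ZQ-QZ\|_\op=\|(I-\Pi)(\tau_hQ-Q\tau_h)\Pi\|_\op\le\|\partial_h\psi\|_\infty .$$
On the range of $\Pi$, the operator $Q$ has an inverse of norm at most $1/\lambda_+$. Since $Z=Z\Pi$, this gives $\|ZQ\|_\op\ge\lambda_+\|Z\|_\op$. Since $Z=(I-\Pi)Z$, we also have $\|QZ\|_\op\le\lambda_-\|Z\|_\op$. By \eqref{gap} and Lemma \ref{smooth},
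\begin{equation}\label{Z}
\|Z\|_\op\le\frac{t^3}{100}\Big(\frac4n+2t^{-25}\Big).
\end{equation}

Put again $P=P_{h,n}$. For $0\le i<n$ we have $\|h^i\|\le\|g^i\|+2\|c\|\le3$. By \eqref{average}, $\|(I-P)\Pi\|_\op\le3/t\le\frac12$. Since $\partial_h\Pi=\Pi\,\partial_h\Pi+Z$, we can write
$$\partial_h\Pi=\frac1n\,\partial_{h^n}\Pi+(I-P)\Pi\,\partial_h\Pi+(I-P)Z .$$
Taking norms, $\|\partial_h\Pi\|_\op\le\frac2n+\frac12\|\partial_h\Pi\|_\op+2\|Z\|_\op$. With \eqref{Z}, this yields
$$\|g^c\|=t\,\|\partial_h\Pi\|_\op\le t\Big(\frac4n+4\|Z\|_\op\Big)\le\frac{t^4}n+t^{-20}.$$
If $\esc(g)>0$, take $n=1/\esc(g)$. If $\esc(g)=0$, let $n$ tend to infinity.
\end{proof}

\subsection{Products and commutators of slowly escaping elements}

This subsection proves Proposition \ref{gleason}. We first construct the bump functions.

\begin{lemma}\label{bump}
Let $N$ be a pseudo-norm, $\theta>0$ and $E\ge1$. Let $B\subset G$ be finite and non-empty, and suppose that $Y=\{g:N(g)\le\theta\}\cdot B$ satisfies $\#Y\le e^E\,\#B$. Then there is a probability measure $\alpha$, supported in $Y$, such that
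$$\|\partial_g\alpha\|_1\le\frac{6E}\theta\,N(g)\qquad\text{for all } g\in G.$$
\end{lemma}

\begin{proof}
Put $u(x)=\min_{b\in B}N(xb^{-1})$, so that $|u(g^{-1}x)-u(x)|\le N(g)$. Define
$$f(x)=\exp\Big(E\,\max\big(0,\,1-u(x)/\theta\big)\Big).$$
Then $f\ge1$ everywhere, $f=1$ outside $Y$, and $f=e^E$ on $B$. The mass $m=\sum_x(f(x)-1)$ satisfies $m\ge(e^E-1)\,\#B\ge\frac12\#Y$. Hence $\sum_{x\in Y}f(x)=m+\#Y\le3m$.

For positive numbers we have $|a-b|\le\max(a,b)\,|\ln a-\ln b|$. If $f(g^{-1}x)\ne f(x)$, the larger of the two values is taken at a point of $Y$. Therefore
$$|f(g^{-1}x)-f(x)|\le\frac{E\,N(g)}\theta\Big((f\mathbf 1_Y)(x)+(f\mathbf 1_Y)(g^{-1}x)\Big).$$
Summing over $x$, we see that $\alpha=(f-1)/m$ has the required property.
\end{proof}

We now assume the hypotheses of Proposition \ref{gleason}, and use Lemma \ref{bump} with $B=V_{1/10}$ and $E=t^7$ in two ways.

First take the pseudo-norm $\|\cdot\|$ and $\theta=\frac1{10}$. We obtain a probability measure $\beta$ with
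\begin{equation}\label{beta}
\supp\beta\subset V_{1/5},\qquad\|\partial_g\beta\|_1\le60\,t^7\,\|g\|.
\end{equation}
Next take any pseudo-norm $N$ such that $N\ge\esc$, and $\theta=1/(20t^4)$. By (c), $\{g:N(g)\le\theta\}\subset V_{1/10}$. We obtain a probability measure $\alpha_N$ with
\begin{equation}\label{alpha}
\supp\alpha_N\subset V_{1/5},\qquad\|\partial_g\alpha_N\|_1\le120\,t^{11}\,N(g).
\end{equation}

In the other direction, every probability measure $\Phi$ supported in $V_{1/2}$ satisfies
\begin{equation}\label{lower}
\|\partial_g\Phi\|_1\ge2\esc(g).
\end{equation}
Indeed, if $g^n\notin V_1$, then $\Phi$ and $\tau_{g^n}\Phi$ have disjoint supports, so $2=\|\partial_{g^n}\Phi\|_1\le n\|\partial_g\Phi\|_1$.

\begin{lemma}\label{product}
There is a pseudo-norm $N$ such that $\esc\le N\le4t^{24}\esc$.
\end{lemma}

\begin{proof}
Given a pseudo-norm $N\ge\esc$, put $\Phi=\alpha_N*\beta$ and $N'(g)=\|\partial_g\Phi\|_1$. This is a pseudo-norm, and $N'\ge\esc$ by \eqref{lower}. We claim that
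\begin{equation}\label{contract}
N'\le2t^{24}\esc+\tfrac12N .
\end{equation}
Fix $g$. If $\esc(g)>0$, let $n=\lceil t^{-24}/\esc(g)\rceil$; otherwise let $n$ be any positive integer. For $0\le i<n$ we have $\esc(g^i)\le t^{-24}$, by \eqref{escbasic}. So (c) gives $\|(g^i)^y\|\le2t^{-20}$ for all $y\in V_1$. As $g$ and $g^i$ commute, \eqref{leibniz}, \eqref{beta} and \eqref{alpha} give
$$\|\partial_{g^i}\partial_g\Phi\|_1\le\|\partial_g\alpha_N\|_1\max_{y\in V_{1/5}}\|\partial_{(g^i)^y}\beta\|_1\le120\,t^{11}N(g)\cdot120\,t^{-13}\le\tfrac12N(g).$$
By \eqref{average}, $\partial_g\Phi=\frac1n\partial_{g^n}\Phi-\frac1n\sum_{i=0}^{n-1}\partial_{g^i}\partial_g\Phi$. Hence $N'(g)\le\frac2n+\frac12N(g)$. This proves \eqref{contract}, after letting $n\to+\infty$ when $\esc(g)=0$.

Let $N_0$ be the pseudo-norm equal to $1$ on $G\setminus\{1\}$, and put $N_{j+1}=N_j'$. By induction, $\esc\le N_j\le4t^{24}\esc+2^{-j}$. The pointwise upper limit of the $N_j$ is the required pseudo-norm.
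\end{proof}

\begin{lemma}\label{commutator}
\begin{itemize}
\item[(i)] For $g\in G$ and $c\in V_1$, we have $\esc(g^c)\le2t^4\esc(g)$.
\item[(ii)] If $\esc(g)\le t^{-5}$ and $\esc(h)\le t^{-5}$, then $\esc([g,h])\le2t^{76}\esc(g)\esc(h)$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of (i)]
Suppose that $\esc(g^c)=1/n>0$. By (c) and \eqref{escbasic}, $1<\|(g^n)^c\|\le t^4n\esc(g)+\frac12$. Hence $1/n\le2t^4\esc(g)$.
\end{proof}

\begin{proof}[Proof of (ii)]
Let $N$ be given by Lemma \ref{product}, and put $\alpha=\alpha_N$ and $\Phi=\alpha*\alpha$. By \eqref{alpha}, $\|\partial_x\alpha\|_1\le480\,t^{35}\esc(x)\le t^{36}\esc(x)$ for all $x\in G$. By (c), $\|h\|\le2/t$, so $\partial_h\alpha$ is supported in $V_1$. From \eqref{leibniz} and (i) we get
$$\|\partial_g\partial_h\Phi\|_1\le\|\partial_h\alpha\|_1\max_{y\in V_1}\|\partial_{g^y}\alpha\|_1\le2t^{76}\esc(g)\esc(h).$$
The same bound holds for $\partial_h\partial_g\Phi$. Since $\partial_g\partial_h-\partial_h\partial_g=\tau_{hg}\,\partial_{[g,h]}$, we obtain $\|\partial_{[g,h]}\Phi\|_1\le4t^{76}\esc(g)\esc(h)$. We conclude by \eqref{lower}.
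\end{proof}

\begin{proof}[End of the proof of Proposition \ref{gleason}]
The set $S=\{g:\esc(g)\le t^{-77}\}$ is symmetric, and $F\subset S\subset V_1$. By Lemma \ref{product}, $F$ is the zero set of a pseudo-norm, so it is a subgroup. By Lemma \ref{commutator}~(i), it is normal in $G_0=\langle S\rangle$.

By Lemma \ref{commutator}~(ii), $\esc([g,s])\le\frac12\esc(g)$ for all $g,s\in S$. By induction, every commutator $[\dots[[s_1,s_2],s_3],\dots,s_k]$ of elements of $S$ belongs to $S$ and has escape norm at most $2^{1-k}$. But $S$ is finite, so $\esc$ takes only finitely many values on $S$. For $k$ large enough, all these commutators therefore lie in $F$. They generate, as a normal subgroup, the $k$-th term of the lower central series of $G_0$. Hence $G_0/F$ is nilpotent.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{effective}]
Take the pseudo-norm of Proposition \ref{construct}. By (a), and by (b) with $\rho=\frac1{10}$,
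$$\#V_1\le K\,\#A\le K\exp(t^7/1.9)\,\#V_{1/10}\le\exp(t^7)\,\#V_{1/10}.$$
So Proposition \ref{gleason} applies, and gives (i). By \eqref{escbasic}, $G_0$ contains $V_\rho$ for $\rho=t^{-77}$. By (b), $A$ is covered by at most $\exp(t^{238})$ left translates of this set. This proves (ii).
\end{proof}

\section{Margulis Lemmas for arbitrary proper actions}\label{sec:margulis}

\emph{The function $\nu$ is defined in \eqref{nu}.}

\begin{theorem}\label{main}
Let $\Gamma$ act properly by isometries on a $\delta$-hyperbolic space $X$, with $\Ent_\Gamma(X)\le H$. Let $x\in X$.
\begin{itemize}
\item[(i)] For every $R\ge0$, the set $\Sigma_R(x)$ is covered by at most $\nu(H(R+19\delta))$ left cosets of a finite-by-nilpotent subgroup of $\Gamma$.
\item[(ii)] For every $r\le\e_0(\delta,H)=1/\big(H\,\nu(1+19\delta H)\big)$, the group $\Gamma_r(x)$ has a finite-by-nilpotent subgroup of index at most $\nu(1+19\delta H)$. In particular it is virtually nilpotent.
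\item[(iii)] If moreover $X$ is proper and $\Gamma\backslash X$ is compact, then $\Gamma_r(x)$ is virtually cyclic for every $r\le\e_0(\delta,H)$.
\end{itemize}
\end{theorem}

\begin{remarks}
(1) \emph{The bound on the entropy is needed.} Let the free group of rank $2$ act on its Cayley tree, with edges of length $r$. The entropy is $(\ln3)/r$, and $\Gamma_r(x)=\Gamma$ at every vertex. So no admissible constant exceeds $(\ln3)/H$.

(2) \emph{Without co-compactness, ``nilpotent'' cannot be replaced by ``cyclic''.} This is shown by the cusps of hyperbolic $3$-manifolds of finite volume.

(3) \emph{In (ii), one cannot bound the index of a nilpotent subgroup.} Indeed, the hypotheses are preserved when $\Gamma$ is multiplied by any finite group acting trivially.

(4) We do not know whether the dependence on $\delta$ is needed. Applied to Cayley graphs, a constant of the form $c/H$ would bound from below the growth rates of all non-elementary hyperbolic groups. This problem is discussed in \cite{BF} and \cite{SS}.
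\end{remarks}

The passage from (i) to (ii) is a classical counting argument, which is also used in \cite[Section 11]{BGT}.

\begin{lemma}\label{cosets}
Let $S$ be a symmetric subset and $G_0$ a subgroup of some group. If $S^n$ is covered by $n$ left cosets of $G_0$, then $\langle S\rangle\cap G_0$ has index at most $n$ in $\langle S\rangle$.
\end{lemma}

\begin{proof}
The sets $G_0\subset SG_0\subset\dots\subset S^nG_0$ are unions of at least one and at most $n$ cosets. So $S^jG_0=S^{j+1}G_0$ for some $j<n$. This set is invariant under left multiplication by $S$, hence it contains $\langle S\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{doubling} to $S=\Sigma_R(x)$, and then Theorem \ref{effective} to the resulting set $A$. With $K=4002\,e^{4003H(R+19\delta)}$, we have
$$\ln\big((1000K)^{240}\big)\le3700+960720\,H(R+19\delta)\le10^6\big(1+H(R+19\delta)\big).$$
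This proves (i).

Put $n=\nu(1+19\delta H)$. If $r\le\frac1{Hn}$, then $\Sigma_r(x)^n\subset\Sigma_{1/H}(x)$. By (i), the latter set is covered by $n$ left cosets of a finite-by-nilpotent subgroup. Lemma \ref{cosets} gives (ii).

When a group acts properly and co-compactly on a proper hyperbolic space, its virtually nilpotent subgroups are virtually cyclic (\cite[Proposition 8.44~(v) and Lemma 5.8~(vii)]{BCGS}). This gives (iii).
\end{proof}

\section{Applications}\label{sec:applications}

\emph{In the first two subsections we combine Theorem \ref{main} with the following result.}

\begin{theorem}[{\cite[Theorem 4.17]{BCGS}}]\label{pingpong}
Let $T$ be a finite symmetric set of isometries of a proper $\delta$-hyperbolic space, with $L(T)\ge\frac{31}2\delta$. Then some $\gamma_0\in T^3$ satisfies $\ell(\gamma_0)\ge\delta$. If moreover $\langle T\rangle$ is discrete and not virtually cyclic, there are $\sigma\in T$ and a choice of sign such that $\gamma_0^{14}$ and $\sigma\gamma_0^{\pm14}\sigma^{-1}$ generate a free semi-group.
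\end{theorem}

\subsection{Exponential growth and transplantation}

\begin{theorem}\label{growth}
Let $\Gamma$ act properly by isometries on a proper $\delta$-hyperbolic space $X$, with $\Ent_\Gamma(X)\le H$. Put $n_0=\nu(35\delta H)$.
\begin{itemize}
\item[(i)] If a finite symmetric set $S\subset\Gamma$ generates a non virtually nilpotent group, then $S^{44n_0}$ contains two elements which generate a free semi-group. In particular $\lim_k\frac1k\ln\#S^k\ge\frac{\ln2}{44n_0}$.
\item[(ii)] Consider any other proper isometric action of $\Gamma$, on an arbitrary metric space $Y$, with $\Ent_\Gamma(Y)\le H'$ for some $H'>0$. Then $\Gamma_r(y)$ is virtually nilpotent for all $y\in Y$ and all $0<r<\frac{\ln2}{44n_0H'}$.
\end{itemize}
\end{theorem}

Compared with \cite[Theorems 5.16 and 6.19~(i)]{BCGS}, the diameter has disappeared and the constants are explicit. If every ball of radius $2\delta$ in $X$ is covered by $P$ balls of radius $\delta$, then every proper action on $X$ has entropy at most $(\ln P)/\delta$. So, for proper actions on proper spaces, (i) also extends \cite[Theorem 1.13]{BF} and makes it explicit.

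\begin{proof}
Suppose that $L(S^{n_0})<16\delta$. Then $S^{n_0}\subset\Sigma_{16\delta}(x)$ for some $x$. By Theorem \ref{main}~(i) and Lemma \ref{cosets}, $\langle S\rangle$ is virtually nilpotent, contrary to the hypothesis. Hence the image $T$ of $S^{n_0}$ in the isometry group of $X$ satisfies $L(T)\ge16\delta$. The action is proper, so its kernel is finite and $\langle T\rangle$ is discrete and not virtually cyclic. Theorem \ref{pingpong} gives two generators of a free semi-group in $T^{44}$. Any lifts of them to $S^{44n_0}$ also generate a free semi-group. This proves (i).

If $\Gamma_r(y)$ is not virtually nilpotent, apply (i) to $S=\Sigma_r(y)$. We get $\#\Sigma_{44n_0rk}(y)\ge2^k$ for all $k$. By \eqref{entlower}, $\ln2\le44n_0rH'$. This proves (ii).
\end{proof}

\subsection{An explicit lower bound for the systole}

A bound of the following kind is proved in \cite[Theorem 5.26]{BCGS} for geodesically complete Busemann spaces, and in \cite{BCGS2} in general. Neither is explicit. Here the diameter cannot be dispensed with, as closed hyperbolic surfaces with a short geodesic show.

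\begin{theorem}
Let a non virtually cyclic group $\Gamma$ act properly by isometries on a proper $\delta$-hyperbolic space $X$, with $\Ent_\Gamma(X)\le H$ and $\diam(\Gamma\backslash X)\le D$. Then every $\gamma\in\Gamma$ of infinite order satisfies
$$\ell(\gamma)\ge\frac{\delta+D}{3\,\nu\big(39H(\delta+D)\big)}.$$
\end{theorem}

\begin{proof}
We use the following classical facts about such an action (see \cite[Propositions 8.42 and 8.44, and the proof of Proposition 5.10]{BCGS}). Elements of infinite order are hyperbolic. Those which lie in a given virtually nilpotent subgroup all have the same pair of fixed points at infinity. The stabilizer of such a pair is virtually cyclic. Finally, $\Sigma_{2D}(x)$ generates $\Gamma$ for every $x$.

Put $\delta'=\delta+D$ and $n=\nu(39H\delta')$, and regard $X$ as a $\delta'$-hyperbolic space. Suppose that $3n\,\ell(\gamma)<\delta'$, and let $T=\{\gamma^k:|k|\le n\}$. By the first part of Theorem \ref{pingpong}, there is $x\in X$ with $L(T,x)\le16\delta'$. For every $\sigma\in\Sigma_{2D}(x)$ we then have $\sigma T\sigma^{-1}\subset\Sigma_{20\delta'}(x)$.

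By Theorem \ref{main}~(i), $\Sigma_{20\delta'}(x)$ is covered by $n$ left cosets of a virtually nilpotent group $G_0$. Two of the elements $\sigma\gamma^k\sigma^{-1}$, $0\le k\le n$, lie in the same coset. So $G_0$ contains a non-trivial power of $\sigma\gamma\sigma^{-1}$, for every $\sigma\in\Sigma_{2D}(x)$, including $\sigma=1$. Hence every such $\sigma$ preserves the pair of fixed points of $\gamma$. It follows that $\Gamma$ is virtually cyclic, a contradiction.
\end{proof}

\subsection{Manifolds with Ricci curvature bounded from below}

Theorem \ref{effective} also gives a numerical value to the Margulis constant in the setting of \cite{KW}. It does not recover the bound on the index of a \emph{nilpotent} subgroup which is proved there for fundamental groups.

\begin{corollary}
Let $\Gamma$ act properly by isometries on a complete connected Riemannian $n$-manifold with $\operatorname{Ric}\ge-(n-1)$. Then $\Gamma_r(x)$ is virtually nilpotent for every point $x$ and every $r\le\exp(-e^{3500n})$.
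\end{corollary}

\begin{proof}
Put $s=10^{-3}$ and $A=\Sigma_s(x)$. Take a maximal subset of $\Sigma_{500s}(x)\cdot x$ whose points are at mutual distances $>s$. The balls of radius $s/2$ centred at these points are disjoint, have the same volume, and lie in the ball of radius $1001s/2$ centred at $x$. By the Bishop-Gromov inequality, there are at most $1001^n(\sinh(0.5005)/0.5005)^{n-1}\le1100^n$ of them. Hence $\#A^{500}\le1100^n\,\#A$.

By Theorem \ref{effective}, $A$ is covered by $m=\lfloor\exp(e^{3400n})\rfloor$ left cosets of a finite-by-nilpotent group. Since $mr\le s$, we have $\Sigma_r(x)^m\subset A$, and Lemma \ref{cosets} applies.
\end{proof}

\section{Appendix: three facts on Gromov-hyperbolic spaces}

\emph{Here $X$ is $\delta$-hyperbolic in the sense of Definition \ref{hyp}, and $\Gamma$ acts on it by isometries. The arguments are standard (compare \cite{Gr}, \cite{BF} and \cite[Sections 4.3 and 8]{BCGS}). We include them because the constants matter.}

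\begin{lemma}\label{chain}
For all points $w,u_0,\dots,u_n$ with $1\le n\le2^k$, we have
$$(u_0|u_n)_w\ge\min_{0\le i<n}(u_i|u_{i+1})_w-k\delta .$$
\end{lemma}

\begin{proof}
By cutting the chain in halves, it is enough to treat $n=2$ and $k=1$. Let $s$ be the minimum on the right, and let $p_i$ be the point at distance $s$ from $w$ on a geodesic $[w,u_i]$. Then $d(p_0,p_2)\le d(p_0,p_1)+d(p_1,p_2)\le2\delta$. Hence $d(u_0,u_2)\le d(w,u_0)+d(w,u_2)-2s+2\delta$, which is the claim.
\end{proof}

\begin{lemma}\label{extension}
Let $T\subset\Gamma$ be a finite symmetric set with $L(T)>9\delta$, and let $y$ satisfy $L(T,y)\le L(T)+\delta$. For every $z\in X$ there is $\sigma\in T$ such that $d(z,\sigma y)>d(z,y)+\delta$.
\end{lemma}

\begin{proof}
Suppose not, and write $d_\sigma=d(y,\sigma y)$. Then $(z|\sigma y)_y\ge\frac12(d_\sigma-\delta)$ for all $\sigma\in T$. Some $d_\sigma$ exceeds $9\delta$, so $d(y,z)>4\delta$. Let $y'$ be the point at distance $2\delta$ from $y$ on a geodesic $[y,z]$.

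If $d_\sigma<5\delta$, then $d(y',\sigma y')\le9\delta$. If $d_\sigma\ge5\delta$, then $(z|\sigma y)_y\ge2\delta$ and $(z|\sigma^{-1}y)_y\ge2\delta$. On a geodesic $[y,\sigma y]$, let $p$ be the point at distance $2\delta$ from $y$, and $q$ the point at distance $2\delta$ from $\sigma y$. Then $\sigma^{-1}q$ is at distance $2\delta$ from $y$ on a geodesic $[y,\sigma^{-1}y]$. By Definition \ref{hyp}, $d(y',p)\le\delta$ and $d(y',\sigma^{-1}q)\le\delta$. Therefore
$$d(y',\sigma y')\le2\delta+d(p,q)=d_\sigma-2\delta\le L(T)-\delta .$$
Altogether $L(T,y')\le\max(9\delta,\,L(T)-\delta)<L(T)$, which is impossible.
\end{proof}

\begin{lemma}\label{log}
Let $S\subset\Gamma$ be a finite symmetric set with $L(S^{2^k})\le9\delta$. Then, for every $x\in X$,
$$L(S^{2^k},x)\le L(S,x)+30\delta+2k\delta .$$
\end{lemma}

\begin{proof}
Choose $z$ with $L(S^{2^k},z)\le10\delta$. Let $\gamma=\sigma_1\cdots\sigma_{2^k}$ with $\sigma_i\in S$, and put $x_i=\sigma_1\cdots\sigma_ix$. Then $|d(z,x_i)-d(z,x)|\le10\delta$ and $d(x_i,x_{i+1})\le L(S,x)$. By Lemma \ref{chain},
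$$(x|\gamma x)_z\ge d(z,x)-10\delta-\tfrac12L(S,x)-k\delta .$$
The result follows, since $d(x,\gamma x)\le2d(z,x)+10\delta-2(x|\gamma x)_z$.
\end{proof}

\begin{thebibliography}{BCGS2}

\bibitem[BGS]{BGS} W.~Ballmann, M.~Gromov, V.~Schroeder. \emph{Manifolds of nonpositive curvature}. Progress in Mathematics 61, Birkh\"auser, 1985.

\bibitem[BCGS]{BCGS} G.~Besson, G.~Courtois, S.~Gallot, A.~Sambusetti. Curvature-free Margulis lemma for Gromov-hyperbolic spaces. arXiv:1712.08386.

\bibitem[BCGS2]{BCGS2} G.~Besson, G.~Courtois, S.~Gallot, A.~Sambusetti. Finiteness theorems for Gromov-hyperbolic spaces and groups. arXiv:2109.13025.

\bibitem[BF]{BF} E.~Breuillard, K.~Fujiwara. On the joint spectral radius for isometries of non-positively curved spaces and uniform growth. arXiv:1804.00748.

\bibitem[BGT]{BGT} E.~Breuillard, B.~Green, T.~Tao. The structure of approximate groups. \emph{Publ. Math. IH\'ES} 116 (2012), 115--221.

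\bibitem[Ca]{Ca} N.~Cavallucci. Continuity of critical exponent of quasiconvex-cocompact groups under Gromov-Hausdorff convergence. arXiv:2105.11764.

\bibitem[CS]{CS} N.~Cavallucci, A.~Sambusetti. Discrete groups of packed, non-positively curved, Gromov hyperbolic metric spaces. arXiv:2102.09829.

\bibitem[CrS]{CrS} E.~Croot, O.~Sisask. A probabilistic technique for finding almost-periods of convolutions. \emph{Geom. Funct. Anal.} 20 (2010), 1367--1396.

\bibitem[DK]{DK} C.~Davis, W.~M.~Kahan. The rotation of eigenvectors by a perturbation. III. \emph{SIAM J. Numer. Anal.} 7 (1970), 1--46.

\bibitem[Gl]{Gl} A.~M.~Gleason. Groups without small subgroups. \emph{Ann. of Math.} 56 (1952), 193--212.

\bibitem[Gr]{Gr} M.~Gromov. Hyperbolic groups. In \emph{Essays in group theory}, MSRI Publ. 8, Springer, 1987, 75--263.

\bibitem[Hr]{Hr} E.~Hrushovski. Stable group theory and approximate subgroups. \emph{J. Amer. Math. Soc.} 25 (2012), 189--243.

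\bibitem[JKR]{JKR} Y.~Jing, Z.~Kong, S.~Roy. Projection and fibering in groups of bounded exponent. arXiv:2609.13021.

\bibitem[KW]{KW} V.~Kapovitch, B.~Wilking. Structure of fundamental groups of manifolds with Ricci curvature bounded below. arXiv:1105.5955.

\bibitem[Sa]{Sa} T.~Sanders. On a nonabelian Balog-Szemer\'edi-type lemma. \emph{J. Aust. Math. Soc.} 89 (2010), 127--132.

\bibitem[SS]{SS} R.~Sauer, E.~Schesler. Non-uniform exponential growth and the decay of growth rates in growing dimensions. arXiv:2605.30163.

\bibitem[ST]{ST} Y.~Shalom, T.~Tao. A finitary version of Gromov's polynomial growth theorem. \emph{Geom. Funct. Anal.} 20 (2010), 1502--1547.

\bibitem[Ta]{Ta} T.~Tao. \emph{Hilbert's fifth problem and related topics}. Graduate Studies in Mathematics 153, Amer. Math. Soc., 2014.

\bibitem[Ya]{Ya} H.~Yamabe. A generalization of a theorem of Gleason. \emph{Ann. of Math.} 58 (1953), 351--365.

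\end{thebibliography}

\end{document}
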